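# Sorting with Priced Comparisons Has a Polynomial, Sublinear Competitive Ratio

Claude

*Autonomous unpublished manuscript*

## Abstract

We study sorting when each pair of elements has its own comparison price. An algorithm is judged by its *competitive ratio*, which is its expected spending divided by the price of the cheapest proof of the sorted order. Charikar et al. asked how small this ratio can be. For arbitrary prices on $n$ elements, the known bounds for randomized algorithms were $\Omega(\log n)$ and $O(n)$. We show that both are polynomially far from the truth. We give a polynomial-time randomized algorithm with ratio $O(n^{2/3}\log^{7/3}n)$, and we prove that every randomized algorithm has ratio $\Omega(n^{1/5})$, even when only four prices occur. The lower bound separates priced sorting from generalized sorting, the special case with prices $1$ and $\infty$, whose ratio was recently shown to be $\Theta(\log n)$.

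## 1 Introduction

Comparisons need not be equally expensive. Ranking two objects may take a table lookup for one pair, a laboratory experiment for a second, and be impossible for a third. The *priced information* model of Charikar *et al.* [4] captures such settings. A querier is given a set, $V$, of $n$ elements and a price $c(u,v)\in[0,\infty]$ for every pair. The querier learns which of $u$ and $v$ is smaller by paying $c(u,v)$, and must recover the hidden total order $v_1<v_2<\dots<v_n$.

A set of comparisons proves this order if and only if it includes every consecutive pair. The cheapest proof therefore costs
$$\mathrm{OPT}=\sum_{i=1}^{n-1}c(v_i,v_{i+1}),$$
which we assume is finite. An algorithm has ***competitive ratio*** $\rho(n)$ if it pays at most $\rho(n)\cdot\mathrm{OPT}$ in expectation, for all prices and all hidden orders.

Two basic questions about this ratio have remained open. Is a sublinear ratio possible for arbitrary prices? If so, is a polylogarithmic ratio possible? We answer yes to the first and no to the second.

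### 1.1 Related Work

Charikar *et al.* [4] pose sorting with priced comparisons as an open problem. The best previous ratio for arbitrary prices is the $O(n)$ of Gupta and Kumar [8]; see the discussion in [10]. Better ratios are known for structured prices [8] and for random prices [2]. There is an $\Omega(n)$ lower bound for finding the maximum [8], but it does not carry over to sorting, because a proof of the maximum can be far cheaper than a proof of the whole order [7, 10]. For randomized sorting, we know of no earlier lower bound beyond the $\Omega(\log n)$ given by unit prices.

Prices in $\{1,\infty\}$ define *generalized sorting*. Huang *et al.* [9] solve it with $\tilde O(n^{3/2})$ comparisons, where $\tilde O$ hides polylogarithmic factors. Kuszmaul and Narayanan [12], building on Lu *et al.* [13], use $\tilde O(\sqrt{mn})$ comparisons when $m$ pairs are allowed. In 2026, Khanna, Putterman, and Song reached $O(n\log^4 n)$ (see [6]). The optimal $O(n\log n)$ is achieved by Daliri and Mackey [6] and, in polynomial time, in [14].

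Less is known when there are several finite prices. Goswami and Jacob [7] obtain ratio $\tilde O(n^{3/4})$ for prices in $\{0,1,n,\infty\}$. Jiang *et al.* [10] obtain $\tilde O(n^{1-1/(2W)})$ for $W$ distinct prices, which gives no saving once $W$ is logarithmic. They also show that a known partition into $w$ sorted chains permits ratio $\tilde O(w)$.

Afshar *et al.* [1] give a method for reconstructing a rooted tree from path queries, which are comparisons when the tree is a path. That method narrows a search by two sampling steps. It estimates the number of descendants of a node from a few random probes. It also closes in on the parent of a node by sampling ancestors and keeping only the candidates below the lowest sample.

**Our Contributions.** We prove the following for arbitrary prices.

- There is a randomized algorithm that always sorts correctly, runs in expected polynomial time, and has competitive ratio $O(n^{2/3}\log^{7/3}n)$ (Theorem 8).
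- Every randomized algorithm has competitive ratio $\Omega(n^{1/5})$ (Theorem 10). This holds even if it may err with probability $1/3$ and all prices lie in $\{0,1,k,\infty\}$, for a suitable $k$.

We do not determine the optimal exponent, which our results place between $1/5$ and $2/3$.

The algorithm first predicts the outcomes of comparisons that it has not made, an approach also taken in [6, 9, 10, 12, 13]. We need far fewer than $n$ errors, and we obtain this accuracy by applying two sampling steps, similar to those of [1], to the errors themselves. There are two obstacles: all elements must share one sample, and the prices may prevent us from sorting it. Our solution resembles the container argument of Kleitman and Winston [11]. Its analysis uses the symmetry of random samples, as in Clarkson and Shor [5], and Occam's razor [3]. The proofs assume only standard tail bounds and bipartite matching.

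## 2 Preliminaries

We write $[m]=\{1,\dots,m\}$ and $\lambda=\lceil\log_2 n\rceil$, and we assume throughout that $n$ exceeds a suitable constant.

**Definition 1 (prediction).** A ***prediction*** for a set, $E$, of pairs directs each pair as an arc. An arc $b\to a$ is ***right*** if $b<a$ and ***wrong*** otherwise.

**Definition 2 (chain).** A ***known chain*** is a set of elements whose relative order follows from the comparisons made so far.

We use the following forms of the Chernoff and Hoeffding bounds.

**Lemma 3.** *Let $X$ be a sum of $t$ independent $0/1$ variables. Then $\Pr[X\le \mathbb E X/2]\le e^{-\mathbb EX/8}$ and $\Pr[X\ge \mathbb EX+t/4]\le e^{-t/8}$.*

## 3 Predicting Comparisons with Few Errors

In this section we ignore prices. We are given a set, $E$, of pairs and an integer $1\le w\le n$, and we may compare only pairs in $E$. We seek a prediction for $E$ with at most $w$ wrong arcs. The set $E$ need not contain the consecutive pairs of the hidden order.

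### 3.1 Algorithm

The algorithm works in stages on a set, $H$, of undecided pairs. A stage guesses directions for $H$ and then gathers nearly all wrong guesses into a set of half the size. It defers that set to the next stage and commits to the other guesses.

A stage with $h=|H|\ge160n\lambda$ uses the parameters
$$d=\Big\lceil \frac hn\Big\rceil,\qquad r=\Big\lfloor \frac{h}{160n\lambda}\Big\rfloor,\qquad K=\Big\lceil \frac{6d\ln n}{r}\Big\rceil,\qquad \delta=\frac1{100K\lambda},$$
$$s=\Big\lceil\frac{16n}{r}\Big\rceil,\qquad t=\lceil 8(s\ln s+2)\rceil,\qquad M=\Big\lceil\frac{2\lambda(s+t)h}{w}\Big\rceil .$$
All samples are uniform and drawn with replacement.

**Algorithm 1:** predict$(E,w)$

Set $H\gets E$. While $|H|\ge160n\lambda$, and for at most $\lambda$ stages, do the following.

1. *Guess.* Compare $\lceil (n+1)\ln n/\delta\rceil$ random pairs of $H$. Direct all of $H$ by any total order consistent with the outcomes.
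2. *Bundle.* Split the arcs entering each element into as few ***bundles*** of at most $d$ arcs as possible. There are at most $n+h/d\le 2n$ bundles.
3. *Screen.* Compare $K$ random arcs of each bundle, and defer the whole bundle if one of them is wrong. Let $U$ be the set of arcs not deferred.
4. *Trim.* Repeat at most $20\lambda$ times, stopping if $U$ is empty:
   - Compare $M$ random arcs of $U$. If fewer than $s+t$ of the draws are wrong, go to Step 5.
   - Otherwise, call shortlist on the first $s+t$ wrong draws. Remove the arcs it returns from $U$ and from their bundles, and defer them.
5. *Commit.* Add the arcs of $U$ to the prediction, and let $H$ be the set of deferred pairs.

At the end, if $|H|<160n\lambda$, compare all pairs of $H$ and direct them correctly. Otherwise, direct them arbitrarily.

The main work is done by shortlist. It gives each element an upper bound, namely the lowest of a shared set of pivots found to lie above it. An arc $b\to a$ is suspect when the bound for $b$ is among the largest in its bundle. We cannot sort the pivots, so we use $t$ further wrong arcs to choose an order that serves in place of the true one.

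**Algorithm 2:** shortlist$(e_1,\dots,e_{s+t})$

1. Write $e_i=(b_i\to a_i)$, and let $\Gamma_i$ be the bundle containing $e_i$. Compare all arcs of $\Gamma_1,\dots,\Gamma_{s+t}$.
2. Let $L:V\to[n]$ give the ranks in the lexicographically first total order consistent with the outcomes of line 1.
3. For each $b\in V$, with $\min\emptyset=\infty$, set
$$\mathrm{key}(b)=\min\{L(a_i): i\le s,\ \text{and } b\to a_i \text{ is a right arc of }\Gamma_i\}.$$
4. From every bundle in $U$, return the $r$ arcs $b\to a$ with the largest $\mathrm{key}(b)$, or all its arcs if there are fewer. Break ties by the name of $b$.

### 3.2 Analysis

**Theorem 4.** *Algorithm 1 runs in polynomial time and makes $O((n^2/w)\log^5 n)$ comparisons, all in $E$. With probability at least $3/4$, its prediction has at most $w$ wrong arcs.*

We begin with the shortlist.

**Lemma 5.** *Suppose that every bundle in $U$ has at most $r/2$ wrong arcs, and that $e_1,\dots,e_{s+t}$ are independent and uniform among the wrong arcs of $U$. Then shortlist returns at most $2nr$ arcs. With probability at least $1/2$, these include at least a quarter of the wrong arcs of $U$.*

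**Proof.** The size bound holds because there are at most $2n$ bundles.

Fix $j>s$. We first show that $e_j$ is returned with probability at least $7/8$. Call an arc $b\to a_j$ of $\Gamma_j$ *high* if $\mathrm{key}(b)>L(a_j)$.

The arc $e_j$ is high. This is clear if $\mathrm{key}(b_j)=\infty$. Otherwise, $\mathrm{key}(b_j)=L(a_i)$ for some right arc $b_j\to a_i$ of $\Gamma_i$. Line 1 then finds both $a_j<b_j$ and $b_j<a_i$, so $L(a_j)<L(a_i)$. High arcs have larger keys than the other arcs of $\Gamma_j$. Hence $e_j$ is returned whenever $\Gamma_j$ has at most $r$ high arcs.

At most $r/2$ high arcs are wrong. To count the right ones, let $J=[s]\cup\{j\}$. For $i\in J$, let $N_i$ be the number of elements $b$ such that

- $\Gamma_i$ contains a right arc leaving $b$, and
- every other $i'\in J$ for which $\Gamma_{i'}$ contains a right arc leaving $b$ has $L(a_{i'})>L(a_i)$.

Then $N_j$ is the number of high right arcs of $\Gamma_j$. Each element is counted for at most one index, so $\sum_{i\in J}N_i\le n$. Permuting $e_1,\dots,e_{s+t}$ changes neither their joint distribution nor $L$. Thus all the $N_i$ have the same expectation, and
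$$\mathbb E N_j\le \frac n{s+1}\le \frac r{16}.$$
By Markov's inequality, $N_j\le r/2$ with probability at least $7/8$, and in that case $e_j$ is returned.

Call $e_{s+1},\dots,e_{s+t}$ the *tests*. The expected number of tests not returned is at most $t/8$. So, with probability at least $3/4$, at least half of the tests are returned.

Now condition on $e_1,\dots,e_s$. The output depends on the tests only through the order that $L$ induces on $a_1,\dots,a_s$. It therefore belongs to a fixed family of at most $s!$ sets. Consider a set in this family that holds less than a quarter of the wrong arcs. By Lemma 3, it contains at least half of the tests with probability at most $e^{-t/8}\le s^{-s}e^{-2}$. By a union bound, the output holds less than a quarter of the wrong arcs with probability at most $1/4+e^{-2}<1/2$. ∎

Since $d\le 2h/n$ and $h/(320n\lambda)\le r\le n/(320\lambda)$, the parameters satisfy
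$$K=O(\lambda^2),\qquad s\ge 8\lambda,\qquad s+t=O(n^2\lambda^2/h),\qquad M=O(n^2\lambda^3/w). \tag{1}$$

**Lemma 6.** *With probability at least $1-1/(4\lambda)$, a stage defers at most $h/2$ pairs and commits at most $w/\lambda$ wrong arcs.*

**Proof.** We bound the probability of failure step by step, assuming each time that the earlier steps have succeeded.

- *Step 1.* A fixed total order that misdirects more than $\delta h$ pairs of $H$ agrees with the sample with probability at most $n^{-(n+1)}$. There are $n!$ orders. So, except with probability $1/n$, the guess has at most $\delta h$ wrong arcs.

- *Step 3.* A bundle with more than $r/2$ wrong arcs survives with probability at most $e^{-Kr/(2d)}\le n^{-3}$. So, except with probability $2/n^2$, no such bundle survives. Also, a bundle $\Gamma$ with $f$ wrong arcs is deferred with probability at most $Kf/|\Gamma|$. The expected number of arcs deferred is therefore at most $K\delta h=h/(100\lambda)$. This number exceeds $h/4$ with probability at most $1/(25\lambda)$.

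- *Step 4, early exit.* If $U$ has more than $w/\lambda$ wrong arcs, the expected number of wrong draws is at least $2(s+t)$. By Lemma 3 and (1), we see fewer than $s+t$ with probability at most $e^{-(s+t)/4}\le n^{-2}$. Thus the loop exits early with more than $w/\lambda$ wrong arcs with probability at most $20\lambda/n^2$.

- *Step 4, full run.* Given the positions of the wrong draws, the arcs passed to shortlist are independent and uniform among the wrong arcs of $U$. Bundles only lose arcs, so Lemma 5 applies to every call. Let $X_i$ be the number of wrong arcs in $U$ after $i$ calls, and let $X_i=0$ if fewer than $i$ calls are made. Then $\mathbb EX_{i+1}\le\frac78\mathbb EX_i$, so $\mathbb E X_{20\lambda}\le n^2(7/8)^{20\lambda}\le 1/n$. Hence a wrong arc remains after a full run with probability at most $1/n$.

These probabilities sum to $1/(25\lambda)+O(1/n)\le1/(4\lambda)$. Finally, Step 4 defers at most $20\lambda\cdot2nr\le h/4$ arcs, so at most $h/2$ are deferred in all. ∎

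**Lemma 7.** *A stage makes $O(n^2\lambda^4/w)$ comparisons.*

**Proof.** By (1), Step 1 makes $O(n\lambda^4)$ comparisons and Step 3 makes $O(n\lambda^2)$. Each of the $O(\lambda)$ iterations of Step 4 makes at most $M+(s+t)d=O(n^2\lambda^3/w+n\lambda^2)$. The bound follows because $w\le n$. ∎

**Proof of Theorem 4.** With probability at least $3/4$, the conclusion of Lemma 6 holds in every stage. Then $|H|$ falls below $160n\lambda$ within $\lambda$ stages, the remaining pairs are directed correctly, and at most $\lambda\cdot w/\lambda=w$ wrong arcs are committed. Lemma 7 bounds the number of comparisons. The computation consists of sampling, topological sorting and sorting by keys, so it takes polynomial time. ∎

## 4 Sorting with Arbitrary Prices

We now restore the prices. We first make all comparisons of price $0$, and we stop if they determine the order. Otherwise $\mathrm{OPT}\ge\mu$, where $\mu$ is the smallest positive price.

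### 4.1 Algorithms

Few consecutive pairs can be expensive relative to OPT. An accurate prediction for the cheap pairs therefore lets us cover $V$ by a small number of known chains, which we then merge. We guess OPT by doubling.

**Algorithm 3:** priced-sort$(V,c)$

Set $w=\lceil n^{2/3}\lambda^{4/3}\rceil$. For $\beta=\mu,2\mu,4\mu,\dots$, do the following.

1. Let $E_\beta$ be the set of pairs of price at most $\beta/w$. Let $D\gets$ predict$(E_\beta,w)$.
2. By bipartite matching, find a largest subset of $D$ in which every element has in-degree and out-degree at most $1$.
3. Compare the arcs of this subset and discard the wrong ones. The remaining arcs partition $V$ into known chains.
4. If there are at most $3w+1$ chains, return the result of merge-chains on them.

The merging method is a version of the idea of Jiang *et al.* [10] mentioned in Section 1.1. We give a direct proof of the bound we need. Each element $v$ has a ***level***, $\ell(v)$, initially $\mu/2$. The ***witnesses*** of $v$ are the elements $u<v$ with $c(u,v)\le\ell(v)$. The method always knows these exactly; at the start, it knows them from the free comparisons. An element not yet reported is a ***candidate*** if all its witnesses have been reported.

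**Algorithm 4:** merge-chains$(C_1,\dots,C_q)$

Repeat until every element has been reported.

1. If there is exactly one candidate, report it as the next element of the order.
2. Otherwise, ***raise*** a candidate $v$ of smallest level. That is, double $\ell(v)$, and update the witnesses of $v$ by one binary search in each chain, among its elements $u\ne v$ with $c(u,v)\le\ell(v)$.

### 4.2 Analysis

**Theorem 8.** *For arbitrary prices, Algorithm 3 returns the hidden order and pays $O(n^{2/3}\log^{7/3}n)\cdot\mathrm{OPT}$ in expectation. Its expected running time is polynomial in $n$ and the bit length of the prices.*

**Lemma 9.** *Given a partition of $V$ into $q$ known chains, Algorithm 4 returns the hidden order and pays at most $12q\lambda\cdot\mathrm{OPT}$.*

**Proof.** The smallest unreported element is always a candidate, so every report is correct. Define the *value* of a raise to be the level just before it. A raise pays at most $2q\lambda$ times its value. Call a raise *idle* if it is applied to the smallest unreported element, and *useful* otherwise.

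At a useful raise of $v_i$, the element $v_{i-1}$ is unreported, so it is not a witness of $v_i$. Hence $\ell(v_i)<c(v_{i-1},v_i)$. Since levels double, the values of all useful raises sum to less than $2\,\mathrm{OPT}$.

An idle raise has value at most the level of some other candidate. That level is less than OPT, so the method terminates.

Now consider a maximal sequence of raises with no report among them. During this sequence, candidates only disappear and levels only grow, so the values are nondecreasing. An idle raise eliminates no candidate, so the last raise of the sequence is useful. The idle raises of the sequence are all applied to one element, so their values sum to at most twice the value of that last raise.

Thus the values of all raises sum to at most $6\,\mathrm{OPT}$, and the lemma follows. ∎

**Proof of Theorem 8.** The chains are verified by comparisons, so Lemma 9 shows that the output is correct and that merging costs $O(w\lambda)\cdot\mathrm{OPT}$.

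Consider an iteration with $\beta\ge\mathrm{OPT}$. At most $w$ consecutive pairs lie outside $E_\beta$. By Theorem 4, with probability at least $3/4$, the prediction $D$ has at most $w$ wrong arcs. In that case $D$ contains at least $n-1-2w$ of the arcs $v_i\to v_{i+1}$, so Step 2 finds at least that many arcs. At least $n-1-3w$ of them survive Step 3. Right arcs form no directed cycle, so they partition $V$ into at most $3w+1$ chains, and the loop ends.

The first value $\beta\ge\mathrm{OPT}$ is less than $2\,\mathrm{OPT}$. The $j$th iteration after it is reached with probability at most $4^{-j}$. The expected sum of the values of $\beta$ is therefore $O(\mathrm{OPT})$.

An iteration makes $O(n^2\lambda^5/w)$ comparisons, each of price at most $\beta/w$. The expected total cost is
$$O\!\left(\frac{n^2\lambda^5}{w^2}+w\lambda\right)\cdot\mathrm{OPT}=O(n^{2/3}\lambda^{7/3})\cdot\mathrm{OPT}.$$
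Both the expected number of iterations and the number of raises of each element are $O(1+\log(\mathrm{OPT}/\mu))$, which gives the running time. ∎

### 4.3 Lower Bound

We now show that a polynomial ratio cannot be avoided.

**Theorem 10.** *For every sufficiently large $n$, there are an integer $k=\Theta(n^{1/5})$ and prices in $\{0,1,k,\infty\}$ on $n$ elements with the following property. For every randomized algorithm that sorts correctly with probability at least $2/3$, there is a hidden order with $\mathrm{OPT}\le7k^3$ on which it pays at least $k^4/400$ in expectation.*

The construction hides a permutation, $\pi$, of $k^2$ objects and an index, $x$, with $k^3$ possible values. A guess for $x$ can be tested at price $k$. It can also be tested at price $1$, but only with knowledge of one entry of $\pi$, and finding an entry takes about $k^2$ comparisons. Both routes cost about $k^4$ in total.

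**Elements.** Let $k\ge8$ and $m=k^2$. There are three kinds of elements.

- For each $j\in[m]$, ***track*** $j$ is the concatenation of the blocks $B_{j,1},\dots,B_{j,m},A_{j,1},\dots,A_{j,m}$. Each block is a sequence of $k+2$ elements, indexed from $0$ to $k+1$.
- For each $x=(i,y)\in[m]\times[k]$, there are two ***couriers***, $Z_x$ and $Z'_x$. Each is a sequence of $m$ elements, indexed from $1$ to $m$. We call $i$ the ***home*** of $x$.
- For each $i\in[m]$, there are four ***markers***, $p_i,q_i,q'_i,p'_i$.

This makes $4k^5+4k^4+4k^2$ elements. We take the largest $k$ for which this is at most $n$. Any leftover elements are placed above all others in a fixed order, and all their comparisons are free. They play no further role.

**Orders.** Let $\pi$ be a permutation of $[m]$. For each $i$, let $j=\pi(i)$, and cut track $j$ just after $B_{j,i}[0]$ and just after $A_{j,i}[k]$. Call the three pieces $F_i$, $G_i$, and $S_i$. For every $y\in[k]$, insert into $G_i$

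- the courier $Z'_{(i,y)}$, between $B_{j,i}[y]$ and $B_{j,i}[y+1]$, and
- the courier $Z_{(i,y)}$, between $A_{j,i}[y-1]$ and $A_{j,i}[y]$.

The ***reference order***, $<_\pi$, consists of three passes, listed from smallest to largest:
$$\underbrace{F_1\,p_1\ \cdots\ F_m\,p_m}_{\text{first pass}}\quad
\underbrace{q_1\,G_1\,q'_1\ \cdots\ q_m\,G_m\,q'_m}_{\text{second pass}}\quad
\underbrace{p'_1\,S_1\ \cdots\ p'_m\,S_m}_{\text{third pass}}.$$
For an index $x$, we obtain the order $<_{\pi,x}$ from $<_\pi$ by moving $Z_x[l]$ to just before $F_l$ and $Z'_x[l]$ to just after $S_l$, for every $l\in[m]$. The hidden order will be $<_{\pi,x}$. The reference order is used only in the analysis.

**Prices.** The prices do not depend on $\pi$ or $x$.

- *Price $0$.* These are the pairs of consecutive elements of a track or a courier, the pairs $\{p_m,q_1\}$ and $\{q'_m,p'_1\}$, and, for all $l<m$ and all indices $x$, the pairs
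$$\{q'_l,\,q_{l+1}\},\qquad\{p_l,\,Z_x[l+1]\},\qquad\{Z'_x[l],\,p'_{l+1}\}.$$
- *Price $1$, with label $(i,j)$.* These pairs join an element of $B_{j,i}$ to $p_i$, to $q_i$, or to an element of some $Z'_{(i,y)}$. They also join an element of $A_{j,i}$ to $q'_i$, to $p'_i$, or to an element of some $Z_{(i,y)}$.
- *Price $k$, with label $x$.* These pairs join an element of $Z_x$ to the first element of a track, or an element of $Z'_x$ to the last element of a track.

All other pairs have price $\infty$.

**Lemma 11.** *Every order $<_{\pi,x}$ has $\mathrm{OPT}\le7k^3$.*

**Proof.** For each $i\in[m]$, the consecutive pairs of positive price are the following.

- Two pairs of price $k$: from $Z_x[i]$ into $F_i$, and from $S_i$ to $Z'_x[i]$.
- Four pairs of price $1$: from $F_i$ to $p_i$, from $q_i$ into $G_i$, from $G_i$ to $q'_i$, and from $p'_i$ into $S_i$.
- Two pairs of price $1$ for each of the at most $2k$ couriers inside $G_i$.

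All other consecutive pairs are free. This includes the two track pairs that close up where $Z_x$ and $Z'_x$ were removed. Hence $\mathrm{OPT}\le m(6k+4)\le7k^3$. ∎

We call a label $(i,j)$ of price-$1$ pairs a ***hit*** if $\pi(i)=j$.

**Lemma 12.** *There is a default outcome for each pair of finite price, independent of $\pi$ and $x$, such that the following hold.*

1. *Under $<_\pi$, every pair of finite price has its default outcome, except possibly price-$1$ pairs whose label is a hit.*
2. *If $x$ has home $i$, then $<_{\pi,x}$ and $<_\pi$ agree on every pair of finite price, except possibly price-$k$ pairs with label $x$ and price-$1$ pairs with label $(i,\pi(i))$.*

**Proof.** All our orders preserve the internal order of each track and each courier, as well as the order of the markers. They also satisfy $p_l<Z_x[l+1]$ and $Z'_x[l]<p'_{l+1}$, whether or not these couriers have been moved. So each free pair has the same outcome in all our orders.

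Next, consider a label $(i,j)$ with $j=\pi(l)$ and $l\ne i$. If $l>i$, then $B_{j,i}$ lies in $F_l$ and $A_{j,i}$ lies in $G_l$. If $l<i$, then $B_{j,i}$ lies in $G_l$ and $A_{j,i}$ lies in $S_l$. In both cases,
$$p_i<B_{j,i}<q_i\qquad\text{and}\qquad q'_i<A_{j,i}<p'_i .$$
Whether or not they have been moved, each $Z'_{(i,y)}$ lies above $q_i$ and each $Z_{(i,y)}$ lies below $q'_i$. These relations fix the outcome of every pair with label $(i,j)$, in all our orders with $\pi(i)\ne j$.

Under $<_\pi$, the first element of each track is in the first pass, each courier is in the second, and the last element of each track is in the third. This fixes the outcomes of the price-$k$ pairs and proves part 1.

For part 2, the two orders can differ only on a pair that includes an element of $Z_x$ or $Z'_x$. Such a pair, if its price is finite, is free, or has price $k$ and label $x$, or has price $1$ and a label $(i,j)$. We showed above that the free pairs and the pairs with $j\ne\pi(i)$ do not change. ∎

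Fix a deterministic algorithm, viewed as a decision tree that never repeats a comparison. If the tree lacks a branch for some outcome, we add a leaf with an arbitrary output. Let $Q=\lfloor k^4/200\rfloor$. The ***reference run*** executes the algorithm on $<_\pi$ until it halts or until its next comparison would bring its spending above $Q$. In particular, this run compares no pair of infinite price.

**Lemma 13.** *Let $g=\lceil m/10\rceil$, and let $\pi$ be uniformly random. The probability that the reference run encounters at least $g$ distinct hits is at most $2^{-g}$.*

**Proof.** List the distinct labels of the price-$1$ pairs compared in the run, in order of first appearance. There are at most $Q$ of them.

Under $<_\pi$, the outcome of a pair with label $(i,j)$ depends only on whether that label is a hit. For a label that is not a hit, this is Lemma 12. For a hit, the construction fixes the places of $B_{j,i}$ and $A_{j,i}$ relative to the markers with subscript $i$ and the couriers with home $i$. All other compared pairs have their default outcomes.

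It follows that the positions of the first $g$ hits in the list determine the run up to the $g$th hit, and hence determine those $g$ labels. Any $g$ specified distinct labels are all hits with probability at most $(m-g)!/m!$. Since $m!/(m-g)!\ge(m!)^{g/m}\ge(m/e)^g$, the probability in question is at most
$$\binom Qg\Big(\frac em\Big)^g\le\Big(\frac{e^2Q}{gm}\Big)^g\le\Big(\frac{e^2}{20}\Big)^g\le2^{-g}.\qquad∎$$

**Proof of Theorem 10.** Choose $\pi$ and $x$ independently and uniformly, and first consider a deterministic algorithm. Call an index *exposed* if the reference run compares a price-$k$ pair labeled with that index, or encounters the hit $(i,\pi(i))$ for its home $i$.

The set of exposed indices depends only on $\pi$. If the run encounters fewer than $g$ hits, this set has size at most
$$\frac Qk+\frac{km}{10}\le\Big(\frac1{200}+\frac1{10}\Big)k^3 .$$

Suppose that $x$ is not exposed. By Lemma 12, the execution on $<_{\pi,x}$ follows the reference run to its end. If the reference run was cut off, this execution spends more than $Q$. If the reference run halted, its output is correct for at most one of the $k^3$ indices, because the orders $<_{\pi,x}$ are distinct.

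By Lemma 13, and since $k\ge8$, the probability that the algorithm is correct and spends at most $Q$ is at most
$$2^{-g}+\frac1{200}+\frac1{10}+\frac1{k^3}<\frac16 .$$

Averaging over random bits gives the same bound for a randomized algorithm. If that algorithm is correct with probability at least $2/3$, then it spends at least $Q+1>k^4/200$ with probability at least $1/2$. Hence its expected cost is at least $k^4/400$ on some order $<_{\pi,x}$, and Lemma 11 completes the proof. ∎

The prices $0$ and $\infty$ are only a convenience. Replacing them by $k^{-2}$ and $k^4$ leaves $\mathrm{OPT}=O(k^3)$. A run that spends at most $Q$ at the new prices also spends at most $Q$ at the old ones. So the ratio is $\Omega(n^{1/5})$ for positive finite prices as well.

**Corollary 14.** *The optimal randomized competitive ratio for sorting $n$ elements with arbitrary comparison prices is $\Omega(n^{1/5})$ and $O(n^{2/3}\log^{7/3}n)$.*
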